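\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,lmodern,microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newtheoremstyle{assert}{.6\baselineskip}{.5\baselineskip}{\itshape}{0pt}{\bfseries}{.}{5pt}{(\thmnumber{#2})}
\theoremstyle{assert}
\newtheorem{as}{}

\DeclareMathOperator{\df}{def}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\eps}{\varepsilon}

\title{How far from bipartite can a near-bipartite graph be?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

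\begin{abstract}
Suppose that every subgraph $H$ of a graph $G$ has an independent set of size at least $(|V(H)|-k)/2$. Confirming a conjecture of Erd\H{o}s and Hajnal, Reed (1999) proved that $G$ can be made bipartite by deleting a number of vertices that depends only on~$k$. We show that the optimal number is $k^{2+o(1)}$.
\end{abstract}

\section{Introduction}

A bipartite graph has an independent set containing at least half of its vertices, and so does each of its subgraphs. An odd cycle has no such set, so this property characterises bipartite graphs. We study what remains of the characterisation when a bounded error is allowed. Write $\alpha(H)$ for the independence number of~$H$, and define the \emph{deficiency} of a graph~$G$ by
\[
\df(G)=\max\{\,|V(H)|-2\alpha(H) : H\text{ is a (possibly null) subgraph of }G\,\}.
\]
A graph of deficiency at most $k$ is called \emph{$k$-near-bipartite}.

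There are two classical senses in which such a graph is close to being bipartite, both proposed by Erd\H{o}s and Hajnal. The first concerns colouring. Folkman~\cite{Fol69} proved that $k$-near-bipartite graphs are $(k+2)$-colourable, which is tight for complete graphs. Bonamy et al.~\cite{Bon19} gave a short proof of this theorem.

The second concerns the least number $\tau(G)$ of vertices whose deletion makes $G$ bipartite. The inequality $\tau(G)\le\df(G)$ would imply Folkman's theorem, but it already fails for a graph on six vertices~\cite{Bon19}. Let $g(k)$ be the supremum of $\tau(G)$ over all $k$-near-bipartite graphs~$G$. Erd\H{o}s and Hajnal conjectured that $g(k)$ is finite (see~\cite{Gya97}), and Reed~\cite{Ree99} proved it. The quantitative problem is among those left by Erd\H{o}s~\cite{Erd}.

\begin{question}
How fast does $g(k)$ grow?
\end{question}

We determine the exponent.

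\begin{theorem}\label{th:main}
There is a constant $c>0$ such that, for every sufficiently large~$k$,
\[
c\,k^2\le g(k)\le k^2\exp\bigl((\log k)^{4/5}\bigr).
\]
In particular, $g(k)=k^{2+o(1)}$.
\end{theorem}

Reed's proof uses the theory of graph minors. He shows that if $\tau(G)$ is huge, then $G$ contains many disjoint odd cycles or a large \emph{Escher wall}, which is a bipartite wall closed up by parity-breaking paths through a crosscap. Polynomial bounds are now known for tools of this kind: see~\cite{CC16,CT21,Haj26} for the grid theorem, where the exponent has recently come down to six, and~\cite{Cho25} for walls with parities. We know of no earlier explicit polynomial upper bound on~$g$, and of no superlinear lower bound. Extracting a wall first is too expensive for Theorem~\ref{th:main}. Treewidth $t$ guarantees a wall of height only $O(\sqrt t)$, and Proposition~\ref{pr:lower} below shows that a second square root is lost in passing from the height of an Escher wall to its deficiency. Our proof of the upper bound uses no grid theorem, although it borrows several techniques developed for that theorem.

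We end this section with the lower bound. The example is a grid version of the Escher wall, a construction of Lov\'asz and Schrijver (see~\cite{Ree99}), in which the edges are subdivided.

\begin{proposition}\label{pr:lower}
For every even $n\ge2$, there is a graph $W$ with $\tau(W)\ge n/2$ and $\df(W)=O(\sqrt n)$.
\end{proposition}

\begin{proof}
Subdivide every edge of the $n\times n$ grid once. Then add a set $M$ of $n$ edges, joining the grid vertex $(i,1)$ to $(n+1-i,n)$ for each~$i$. Deleting fewer than $n/2$ vertices leaves a column and two rows $i$ and $n+1-i$ intact. With an edge of~$M$, they contain an odd cycle.

Let $H$ be a subgraph of~$W$. Contract each component of $H-M$ that is incident with an edge of $M\cap E(H)$, and delete the other components. We obtain a multigraph $J$ with at most $2n$ vertices. Drawing the grid in a disc and $M$ through a crosscap embeds $J$ in the projective plane so that all odd cycles are one-sided. Hence any two odd cycles of $J$ meet, and every tree-decomposition of $J$ has a bag meeting all of them. As $J$ has no $K_7$ minor, its treewidth is $O(\sqrt n)$~\cite{AST90}. So $J-X$ is bipartite for some set $X$ of size $O(\sqrt n)$.

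Deleting the components in $X$ from $H$ leaves a bipartite graph: give each grid vertex the colour that its component has in $J-X$. Take its larger colour class, and add the subdivision vertices of the components in~$X$. This set is independent. A component with $p$ grid vertices and $s$ subdivision vertices has between $p+s-1$ and $2s$ edges, so $s\ge p-1$. Therefore $|V(H)|-2\alpha(H)\le|X|$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}

It remains to prove the upper bound. Let $G^*$ be $k$-near-bipartite, and put $\tau=\tau(G^*)$ and $L=\log\tau$. We may assume that $L$ exceeds any given constant.

We look for about $\sqrt\tau$ disjoint paths, the \emph{laps}, closed up into cycles by parity-breaking edges, together with odd paths between them, the \emph{rungs}. An independent set that contains nearly every second vertex of the cycles must use one colour class on about half of the laps and the other class on the rest. It then loses a vertex on many rungs. We can control the parity of a rung only if it is attached at certain cycles, the \emph{cells}. We shall find about $\tau$ cells. The main step,~\eqref{as:main}, threads the laps through the cells so that they are well connected to each other by paths that touch them at cells only.

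``Disjoint'' means vertex-disjoint, and a \emph{linkage} is a set of disjoint paths. Losses are measured by a parameter $\lambda\ge L$, which equals $L$ unless stated otherwise. We write $a\gtrsim b$, or $b\lesssim a$, if $a\ge b/\lambda^{O(1)}$. The exponents hidden in a conclusion depend only on those hidden in the hypothesis. The letter $\kappa$ stands for a sufficiently big constant, chosen anew at each use, and a number is \emph{large} if it exceeds~$\lambda^\kappa$.

Let $\beta(F)$ be the least number of edges whose deletion makes a graph $F$ bipartite. We first reduce the degrees. The proof combines the linkages of Reed, Smith and Vetta~\cite{RSV04} with a signed form of the cut-matching game of Khandekar, Rao and Vazirani~\cite{KRV09}; a game of this type appears in~\cite{SYY25}.

\begin{as}\label{as:degree}
The graph $G^*$ has a subgraph $F$ of maximum degree $O(L^2)$ with $\tau\lesssim\beta(F)\le\tau$.
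\end{as}

\begin{proof}
Let $G^*-X$ be bipartite with $|X|=\tau$, and call its classes positive and negative. Replace each $x\in X$ by a positive vertex $x^+$ and a negative vertex~$x^-$, and lift each edge of $G^*$ to one edge joining opposite signs. For every $\sigma\in\{\pm1\}^X$, the new graph has $\tau$ disjoint paths from the vertices $x^{\sigma(x)}$ to the vertices $x^{-\sigma(x)}$. Indeed, suppose that a smaller separator exists. Delete it and reverse the signs in all components that contain some $x^{\sigma(x)}$. Now $x^+$ and $x^-$ have the same sign whenever both survive, which contradicts the minimality of~$X$.

Fix such a linkage. Define an orthogonal matrix $S$ by $(Sv)_y=-\sigma(x)\sigma(y)v_x$, where the path starting at $x^{\sigma(x)}$ ends at $y^{-\sigma(y)}$. If a colouring $v\colon V(G^*)\to\{\pm1\}$ is proper on the edges of this path, then $(Sv)_y=v_y$.

Let $P$ be an $X\times X$ matrix with rows $P_x$ and Frobenius norm $\|P\|$. Let $u=Pz$ with $z$ standard Gaussian. By the Paley--Zygmund inequality and the Gaussian tail bound, with positive probability $|u|^2\ge\|P\|^2/2$ and $(u_x\pm u_y)^2\le10L|P_x\pm P_y|^2$ for all $x,y$. Let $\sigma$ be the sign vector of such a~$u$. Then $\langle u,Su\rangle\le0$, so $10L\|P-SP\|^2\ge|u-Su|^2\ge\|P\|^2$. Thus replacing $P$ by $(P+SP)/2$ multiplies $\|P\|^2$ by at most $1-1/(40L)$.

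Starting from the identity, we reach $\|P\|\le1/2$ after $q=O(L^2)$ steps $S_1,\dots,S_q$. Every $v\in\{\pm1\}^X$ then satisfies $\sqrt\tau/2\le|v-Pv|\le\sum_i|v-S_iv|/2$. So every $2$-colouring is improper on at least $\tau/(4q^2)$ paths of one of the $q$ linkages. Take the union of their images in~$G^*$, and delete edges if necessary to ensure that $\beta\le\tau$.
\end{proof}

Let $G$ be a non-bipartite subgraph of this graph for which $\beta(G)/\df(G)^2$ is maximum, and put $K=\beta(G)$. It suffices to prove that $K/\df(G)^2\le\exp(L^{0.78})$, since then $\tau\lesssim k^2\exp(L^{0.78})$, which implies the theorem. We may therefore assume that $\exp(L^{0.78})\le K\le e^L$. Deficiency is superadditive over disjoint subgraphs, so the choice of $G$ gives
\begin{equation}\label{eq:roots}
\sum_i\sqrt{\beta(G_i)}\le\sqrt K\qquad\text{for all disjoint subgraphs $G_1,G_2,\dots$ of $G$.}\tag{$*$}
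\end{equation}

\subsection*{Linked sets}

From now on, graphs have maximum degree $\lesssim1$. \emph{Terminals} form multisets of at most $e^{2L}$ vertices with multiplicities~$\lesssim1$. Let $\delta(U)$ be the set of edges leaving a vertex set~$U$. For $0<\theta\le1$, a multiset $T$ is \emph{$\theta$-linked} in a graph $F$ if
\[
|\delta(U)|\ge\theta\min\{|T\cap U|,|T\setminus U|\}\qquad\text{for all }U\subseteq V(F).
\]
It is \emph{linked} if this holds for some $\theta\gtrsim1$. The \emph{boundary} of $U$ is the multiset formed by $T\cap U$ and the ends in $U$ of the edges of~$\delta(U)$. Its size is denoted by~$\partial U$. The following facts are standard: see~\cite{CKS05,CC16} for (a)--(d) and~\cite{CHR03} for~(e).

\begin{as}\label{as:facts}
Let $T$ be a multiset of terminals in $F$.
\begin{enumerate}[\upshape(a)]
\item Let $T$ be linked. If the elements of $T'$ are joined to elements of $T$ by paths that use each edge and each element of $T$ only $\lesssim1$ times, then $T\cup T'$ is linked in the union of $F$ and these paths.
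\item Let $T$ be linked. Any balanced supplies and demands of at most one unit per terminal are met by a flow with $\lesssim1$ units through each vertex.
\item A tree with at least $s\ge1$ terminals can be partitioned into subtrees, each with at least $s$ and $\lesssim s$ terminals. If $T$ is $\theta$-linked in~$F$, the tree lies in $F$ and $s\ge1/\theta$, then every set with at most one terminal in each subtree is $\frac12$-linked in~$F$.
\item For $0<\eta\le1$, every vertex set $U$ has a partition into sets $W$ with $\sum\partial W\le(1+\eta)\partial U$ such that any at most $e^{2L}$ elements of the boundary of $W$ are $\frac{\eta}{100L}$-linked in $F[W]$.
\item Let $\cP$ be a linkage, let $S$ consist of one end of each path, and suppose that there are $q$ disjoint paths from a set $Y$ to~$S$. Then one can omit $q$ paths of $\cP$ so that their ends in $S$ are joined to $Y$ by $q$ disjoint paths that avoid the other paths of~$\cP$.
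\end{enumerate}
\end{as}

\begin{proof}
For (a), a cut with $c$ edges meets $\lesssim c$ of the paths, and one of its sides contains $\lesssim c$ elements of~$T$. Part (b) is the max-flow min-cut theorem. For (c), root the tree, repeatedly split off a minimal rooted subtree with at least $s$ terminals, and add the remainder to an adjacent subtree. A cut with $c$ edges splits at most $c$ subtrees, and one of its sides contains at most $c$ whole subtrees.

For (d), put $\theta=\eta/(100L)$ and $\phi(x)=1+32\theta\sum_{j=1}^x\min\{j,e^{2L}\}/j^2$, so that $\phi\le1+\eta$. If a part fails the condition, split it along a cut with $c<\theta\min\{x_1,e^{2L}\}$ edges, where $x_1\le x_2$ count its boundary on the two sides. As $x_1(\phi(x_1+x_2)-\phi(x_1+c))\ge4c$, this does not increase $\sum\partial W\cdot\phi(\partial W)$.

For (e), move along each of the $q$ paths from $Y$ until it meets~$\cP$. Each member of $\cP$ holds the visitor nearest to its end in~$S$, and the other visitors move on. A path that reaches its last vertex is held for ever. When all are held, continue each along its holder to~$S$.
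\end{proof}

Scaling the flow in (b) and applying the integrality theorem gives a linkage of size $\gtrsim x$ between any two disjoint $x$-element parts of~$T$. If the sources come in classes, each class keeps its share up to rounding. The same applies to a sequence, or a cyclic sequence, of disjoint subgraphs in which consecutive members are joined by $x$ disjoint edges or paths with linked ends: direct these forwards, add up the flows, and scale once. The loss does not depend on the length of the sequence. We call this \emph{routing}.

We also use the \emph{cut-matching theorem}~\cite{KRV09}. Given a set of even size~$p$, one can name $O(\log^2p)$ bisections in turn so that, whichever perfect matching across each is given in reply, the set is $\frac12$-linked in the multigraph formed by the matchings.

The next statement divides almost all of a linkage among small linked subgraphs. It is related to the slicing and the crossbars of Chuzhoy and Tan~\cite{CT21}.

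\begin{as}\label{as:lanes}
Let $10\le h\lesssim1$, and let $\cP$ be a linkage of large size $x$ whose ends are linked in~$F$. There are $\gamma\gtrsim1$ and disjoint subgraphs of~$F$, called \emph{lanes}, with the following properties.
\begin{enumerate}[\upshape(a)]
\item Each lane contains between $1$ and $x/h$ paths of~$\cP$, and their ends are $\Omega(1/L)$-linked in it. Together the lanes contain at least $0.9x$ paths.
\item For every family $\cB$ of lanes containing $y\le\gamma x$ paths in total, there is a subgraph $Z$ disjoint from these lanes and joined to them by $\gtrsim y$ edges whose ends are linked in~$Z$. A lane with $r$ paths is incident with at most $r$ of these edges. Their ends in the lane, together with the ends of its paths, are $\Omega(1/L)$-linked in it.
\end{enumerate}
\end{as}

\begin{proof}
Let $T$ be the multiset of ends. We first construct a subgraph $F'$ containing~$\cP$, in which $T$ is still linked, and a set $D$ of at most $x/100$ edges such that every component of $F'-D$ has at most $x/h$ terminals.

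Start with a tree $F'$ containing~$\cP$. Partition it as in~\eqref{as:facts}(c), with $s=\lambda^\kappa$, into an even number $p\le2x/s$ of subtrees, and let $D$ consist of the edges between them. Choose one terminal in each subtree; these are $\frac12$-linked in~$F$. Apply the cut-matching theorem to them. Given a bisection, take an integral flow of minimum cost in $F$ with unit supplies on one side and unit demands on the other. Here each edge has capacity $2$ in either direction, and costs $0$ if it lies in $F'$ and $1$ otherwise. Reply with the matching defined by the flow paths, and add their edges to~$F'$.

By duality there is a potential $\pi$ such that $\pi(v)-\pi(u)$ is at least the cost of $uv$ if this arc carries flow, and at most its cost if it is not saturated. Thus flow never goes down, every new edge joins different potentials, and every edge of $F'$ that joins different potentials carries flow upwards. In particular, each threshold for $\pi$ is crossed by at most $p$ edges of~$F'$. Choose $O(h)$ thresholds so that each resulting slab has at most $x/h$ terminals or has constant potential, and add the edges that cross them to~$D$. A slab of constant potential contains no new edge, so the condition on $F'-D$ is preserved.

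After $O(L^2)$ rounds, $|D|=O(phL^2)\le x/100$ and the chosen terminals are linked in~$F'$. By~\eqref{as:facts}(a), $T$ is $\theta$-linked in $F'$ for some $\theta\gtrsim1$.

We now work in~$F'$. Apply~\eqref{as:facts}(d) with $\eta=1/100$ to the vertex set of each component of $F'-D$. At most $x/40$ edges join different parts, so all but $x/40$ paths lie in parts. The lanes are the subgraphs induced by the parts that contain $r\ge1$ paths and are left by at most $r$ edges. The other parts contain at most $x/20$ paths. This gives~(a).

For (b), let $\gamma=\theta/100$, and apply~\eqref{as:facts}(d) with $\eta=\gamma$ to the set of vertices outside the lanes of~$\cB$. With these lanes we get a partition having fewer than $\theta x$ edges between its parts. Hence some part $Z_0$ has more than $x$ terminals, and it is not a lane of~$\cB$. Route $\gtrsim y$ disjoint paths from the lanes of $\cB$ to terminals in~$Z_0$, and shorten them so that only their first vertices lie in these lanes. Let $Z$ consist of $F'[Z_0]$ and these paths without their first vertices. Their first edges are as required.
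\end{proof}

\begin{as}\label{as:fork}
Let $\cP$ be a linkage of large size $x$ with linked ends, divided into two equal classes. Some subgraph contains $\gtrsim x$ paths of one class, whose ends are linked in it, and is disjoint from $\gtrsim x$ paths of the other class.
\end{as}

\begin{proof}
Apply~\eqref{as:lanes} with $h=10$. A lane with at least $\gamma x/4$ paths will do, since each class has at least $0.3x$ paths in other lanes. Suppose that there is none. For $i=1,2$, the lanes in which at least a quarter of the paths have class $i$ contain at least $0.15x$ paths. Choose disjoint families $\cB_1,\cB_2$ of such lanes, each containing between $\gamma x/4$ and $\gamma x/2$ paths, and take $Z$ for their union. At least half of the edges to $Z$ come from one family, say~$\cB_1$. Add its lanes and these edges to~$Z$. From a lane with $e$ such edges, select $\lceil e/4\rceil$ paths of class~$1$. Their ends are linked by~\eqref{as:facts}(a) and~(b), and the paths in the lanes of $\cB_2$ are avoided.
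\end{proof}

The proof of the next statement adapts the construction of good routers by Chekuri and Chuzhoy~\cite{CC16}.

\begin{as}\label{as:two}
Let $s_1,t_1,\dots,s_x,t_x$ be linked in~$F$, where $x$ is large. There are disjoint subgraphs $X,Y$ joined by $\gtrsim x$ edges, and a set $I$ of $\gtrsim x$ indices, such that the $s_i$ with $i\in I$ lie in~$X$, and the $t_i$ with $i\in I$ lie all in $X$ or all in~$Y$. In each of $X$ and $Y$, these terminals together with the ends of the joining edges are linked.
\end{as}

\begin{proof}
Let the terminals be $\theta$-linked, and put $R=\theta x/1000$. Call $U$ \emph{small} if $\partial U\le R$. Cover $V(F)$ by small sets so that $\sum\partial U$ is minimum. As $\partial(U\setminus W)+\partial(W\setminus U)\le\partial U+\partial W$, we may assume that the cover is a partition. The number $q$ of edges between its parts is at least $\theta x=1000R$. Colour the parts at random with two colours. The number of those edges with both ends of a given colour has mean $q/4$ and variance at most $qR/2$. So for some colouring it is at least $q/8$ for both colours.

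Let $U$ be the union of the parts of one colour. Their boundaries sum to at least $\partial U+q/4$, and $\partial U\le3q/\theta$. By~\eqref{as:facts}(d) with $\eta=\theta/20$, there is another partition of $U$ with a smaller sum. One of its parts lies in no small set, as otherwise we would obtain a better cover. We thus get disjoint sets $W_1,W_2$ as in~\eqref{as:facts}(d). By Menger's theorem, each is joined to at least $R$ terminals by edge-disjoint paths.

By~\eqref{as:facts}(b), there are a path from each terminal to $W_1\cup W_2$ and $\gtrsim x$ paths from $W_1$ to~$W_2$, which together use each edge $\lesssim1$ times. We take them minimal, so they reach $W_1$ and $W_2$ at boundary elements. By symmetry, the path from $s_i$ ends in $W_1$ for a set $I$ of at least $x/2$ indices. Let $y=\lceil x/\lambda^\kappa\rceil$. If $F-W_2$ has $y$ edge-disjoint paths from distinct terminals $t_i$ with $i\in I$ to~$W_1$, keep only these indices and take $X=F-W_2$ and $Y=F[W_2]$.

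Otherwise there is a set $U\supseteq W_1$, disjoint from~$W_2$, that contains fewer than $y$ of these $t_i$ and is left by fewer than $y$ edges of $F-W_2$. Discard the $\lesssim y$ paths that use these edges or start at these~$t_i$, and the corresponding indices. Take $X=F[U]$ and $Y=F-U$. The remaining paths from the $s_i$ lie in~$X$, and those from the $t_i$ lie in $Y$ and end in~$W_2$.

In both cases, the joining edges are the last edges of the remaining paths from $W_1$ to~$W_2$, and linkedness follows from~\eqref{as:facts}(a).
\end{proof}

A \emph{chain of width $y$} from $T_1$ to $T_2$ is a sequence of disjoint subgraphs in which consecutive members are joined by matchings of size~$y$, the first member contains $y$ elements of~$T_1$, the last contains $y$ elements of~$T_2$, and the resulting $2y$ terminals of each member are $\frac12$-linked in it. This is a form of the path-of-sets system of~\cite{CC16}. Chuzhoy~\cite{Chu15} proved a statement of the following kind for graphs of bounded degree.

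\begin{as}\label{as:chain}
Let $T_1\cup T_2$ be linked, with $|T_1|=|T_2|=x$, and let $b\ge2$. There is a chain from $T_1$ to $T_2$ with $b$ members and width at least $x/\lambda^{O(\log b)}$, provided that this number is large.
\end{as}

\begin{proof}
Let $b=2$. Pair $T_1$ with $T_2$ and apply~\eqref{as:two}. If the $t_i$ lie in~$Y$, use $X$ and~$Y$. Otherwise route a linkage in $X$ to the ends of the joining edges, with equally many paths from $T_1$ and~$T_2$, and apply~\eqref{as:fork}. One member is the resulting subgraph. The other is $Y$ with the avoided paths and their edges to~$Y$. In both cases, \eqref{as:facts}(c) shows that we can make the terminals $\frac12$-linked by a selection in which each terminal or joining edge conflicts with $\lesssim1$ others. A greedy selection keeps $\gtrsim x$ of each kind.

Splitting the second member again gives three members. For larger~$b$, leave the middle one as it is and treat the other two recursively, asking for at most $b/2$ members in each.
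\end{proof}

\subsection*{Cells}

\begin{as}\label{as:ring}
The graph $G$ contains a cyclic sequence of $15$ disjoint subgraphs, consecutive ones being joined by matchings of size $\gtrsim K$ whose ends are linked in each member. The vertices can be given signs so that the edges of one matching, the \emph{twist}, join equal signs, and all other edges of the members and matchings join opposite signs.
\end{as}

\begin{proof}
Give signs to $V(G)$ so that the set $M$ of edges joining equal signs has size~$K$. We claim that the ends of $M$ are $\frac12$-linked in $G-M$. Consider a cut of $G$ with $c$ edges outside $M$ and $c'$ edges in~$M$; then $c'\le c$. Let $\beta_1\le\beta_2$ be the values of $\beta$ on its sides $U_1,U_2$. We have $K\le\beta_1+\beta_2+c$, while~\eqref{eq:roots} gives $K\ge3\beta_1+\beta_2$. So $2\beta_1\le c$. Changing the signs in $U_1$ to the better of two opposite optimal choices shows that $|M\cap E(G[U_1])|+c'\le\beta_1+(c+c')/2$. Hence $U_1$ contains at most $2\beta_1+c\le2c$ ends of~$M$, as claimed.

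It suffices to find disjoint subgraphs $C$ and~$Y$, each properly signed, that are joined by $\gtrsim K$ edges with equal signs and $\gtrsim K$ edges with opposite signs, all ends being linked. Indeed, \eqref{as:chain} then gives a chain of $14$ members in $C$ from the edges of one kind to those of the other. Apply~\eqref{as:two} in $G-M$ to the pairs given by~$M$. If the $t_i$ lie in~$Y$, we take $C=X$. Otherwise let $F$ be $X$ together with the selected edges of~$M$, and let $A$ be the set of ends in $X$ of the joining edges.

We show that $F$ has $y=\lceil K/\lambda^\kappa\rceil$ disjoint paths between vertices of~$A$, each with an odd number of edges in~$M$. By a theorem of Chudnovsky et al.~\cite{Chu06}, if there are no $y$ disjoint such paths, then a set $S$ of at most $2y-2$ vertices meets all of them. One component $X'$ of $X-S$ contains all but $\lesssim y$ terminals. Add a vertex adjacent to $A\cap V(X')$, and then delete it together with the edges of its block. This divides $X'$ into disjoint connected pieces, each with exactly one vertex of the block, and hence with at most one vertex of~$A$. Two vertices in different pieces have disjoint paths to $A$ in~$X'$, so no selected edge of $M$ joins different pieces. A piece spanning such an edge yields an odd cycle, so by~\eqref{eq:roots} there are at most $\sqrt K$ such pieces. Their union contains $\gtrsim K$ terminals, misses most of~$A$, and is left by $\lesssim\sqrt K+y$ edges of~$X$. This contradicts linkedness.

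Apply~\eqref{as:lanes} to these $y$ paths with $h=200K/y$. By~\eqref{eq:roots}, the lanes in which $\beta$ exceeds half the number of paths contain at most $\sqrt{y/h}\cdot\sqrt{2K}=y/10$ paths in total. Discard them. Give optimal signs to each other lane and delete its edges that join equal signs. At least half of its paths survive, and so does at least half of each of its cuts.

If one of these lanes had at least $\gamma y/2$ paths, let it be~$C$. Otherwise take a family of them with between $\gamma y/2$ and $\gamma y$ paths, and the corresponding subgraph~$Z$. Make $Z$ bipartite in the same way, and reverse the signs of lanes so that at least half of the edges to $Z$ join opposite signs. Let $C$ consist of $Z$, the family and these edges. From a lane with $e$ such edges, select $\lceil e/2\rceil$ surviving paths. In both cases $C$ is properly signed and contains $\gtrsim K$ of the paths, with linked ends. Each closes up to an odd cycle through~$Y$, so its two edges to $Y$ are of different kinds.
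\end{proof}

\begin{as}\label{as:cells}
There is a subgraph of~$G$, with signs, that contains $\gtrsim K$ and at most $K$ disjoint cycles, called \emph{cells}, with the following properties. After each cell is contracted to a vertex, the subgraph is the edge-disjoint union of a graph $G_0$ and a tree~$\Theta$, whose common vertices are exactly the cells. Moreover:
\begin{enumerate}[\upshape(a)]
\item $G_0$ consists of a cyclic sequence of at least three disjoint subgraphs with linked terminals. Two consecutive members $A$ and $B$ are joined through the cells: each cell has degree two in~$G_0$, with one neighbour in each. All other consecutive members are joined by matchings of size $\gtrsim K$.
\item The two edges of $G_0$ at a cell meet its cycle in vertices of opposite signs, its \emph{poles}. No edge of $\Theta$ is attached at a pole.
\item The matching incident with $A$ is the twist: its edges join equal signs, and all other edges join opposite signs.
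\end{enumerate}
\end{as}

\begin{proof}
Index the members $X_i$ of~\eqref{as:ring} periodically by the integers, from left to right. Propagate the signs so that all matchings join opposite signs; then $X_{i+15}$ is $X_i$ with its signs reversed. Route disjoint cycles around the sequence that traverse each member $x\gtrsim K$ times. Extend the traversals of $X_i$ by the matching edges at their ends, and connect them inside $X_i$ into a tree $T_i$ whose leaves are their $x$ left ends and $x$ right ends.

Partition $T_i$ into $\gtrsim K$ subtrees with at least $\lambda^\kappa$ of these leaves each. At least half of the subtrees are left by at most two edges. Each of these contains a path with $300$ inner vertices of degree at least three in~$T_i$. For some $90$ consecutive such vertices, all branches of $T_i$ hanging from the path lie inside the subtree. The branches at any three consecutive ones contain both a left and a right leaf, since three disjoint traversals cannot escape through two edges. Hence we find vertices $v_1,\dots,v_{11}$ of the same sign, in this order, each having a branch with a left leaf. Some vertex between $v_5$ and~$v_7$, inclusive, has a branch with a right leaf. Call the path to this leaf a \emph{leg}, and call the paths from $v_1,\dots,v_4,v_8,\dots,v_{11}$ to their left leaves its \emph{teeth}. A path of $T_i$ between the leaves of two legs passes through the first vertices of four teeth of each, and contains no other vertex of any tooth except first vertices.

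Keep $\gtrsim K$ legs whose teeth start at a common sign~$\sigma_i$. With left and right exchanged, we obtain another family of legs and a sign~$\sigma'_i$. There are $i$ and $j\in\{i+5,i+10\}$ with $\sigma_i\ne\sigma'_j$. Otherwise $\sigma_i=\sigma'_{i+10}=\sigma_{i+5}$ for all~$i$, whereas $\sigma_{i+15}=-\sigma_i$.

Route $\gtrsim K$ disjoint paths through $X_{i+1},\dots,X_{j-1}$ from the right-facing legs of $T_i$ to the left-facing legs of~$T_j$. Add the minimal subtrees of $T_i$ and $T_j$ that contain the legs used. The resulting graph has $\gtrsim K$ more edges than vertices, so every set of vertices meeting all its cycles has size $\gtrsim K$. The theorem of Erd\H{o}s and P\'osa~\cite{EP65} says that a graph has either $p$ disjoint cycles or such a set of size $O(p\log p)$. We thus get $p$ disjoint cycles, where $K\lesssim p\le K$. Each has four teeth to $X_{i-1}$ and four to~$X_{j+1}$, of opposite signs, and all these teeth are disjoint.

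Prolong the right teeth along the traversals of $X_{j+1}$ into~$X_{j+2}$. We can connect all $p$ cycles by $p-1$ paths of~$X_{j+1}$, each of which joins two of these teeth and otherwise avoids them. At least $p/2$ cycles have a right tooth that is not touched. These are the cells. For each cell, add one left tooth to $X_{i-1}$ and one untouched right tooth to~$X_{j+2}$, without their first vertices, to form $A$ and~$B$. The other members of $G_0$ are $X_{j+3},\dots,X_{i+13}$. Finally, take the union of the $p$ cycles, the touched teeth without their last vertices, and the connecting paths. Contract the cells, and let $\Theta$ be a spanning tree.
\end{proof}

\subsection*{Tied linkages}

A \emph{gate of size $x$} consists of the following.
\begin{itemize}
\item Two disjoint subgraphs $A,B$ of~$G_0$, and $x$ cells outside them, each with a neighbour in both. Their union, with the edges of $G_0$ at these cells, is the \emph{region} of the gate.
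\item Sets $\In\subseteq V(A)$ and $\Out\subseteq V(B)$ of size~$x$ which, together with the neighbours of the cells, are $\frac12$-linked in $A$ and in~$B$, respectively.
\item Disjoint subtrees of~$\Theta$, the \emph{rows}, which cover the $x$ cells.
\end{itemize}
It is an \emph{$(n,m)$-gate} if it has $n$ rows, each with exactly $m$ of its cells. Two gates are \emph{disjoint} if their regions are disjoint and their rows are disjoint.

\begin{as}\label{as:trim}
Consider a gate of size $x$ with at most $n$ rows, where $x/n$ is large, and allow its terminals to be merely linked. It contains an $(n,m)$-gate for every positive integer $m\le x/(\lambda^\kappa n)$.
\end{as}

\begin{proof}
As in~\eqref{as:chain}, we restore $\frac12$-linkedness while keeping $x'\gtrsim x$ cells. Rows with fewer than $m$ cells contain at most $x'/2$ of them. By~\eqref{as:facts}(c), the other rows can be cut into at least $n$ subtrees with at least $m$ cells each.
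\end{proof}

Let $\cP$ be a linkage in a subgraph $U$ of~$G_0$, and let some rows be given. Let $H(\cP)$ be the union of $\cP$, the graph $U-V(\cP)$ and the rows. Thus in $H(\cP)$ the paths of $\cP$ can be left only at cells. We say that $\cP$ is \emph{$\rho$-tied} if every red--blue colouring of the vertices of $H(\cP)$ with at least $y$ entirely red paths and at least $y$ entirely blue paths has at least $\rho y$ bichromatic edges. In a gate, $U$ is its region and the rows are its rows.

This property is preserved when we discard paths, enlarge $U$ or the rows, or prolong the paths outside the old~$U$. It is also additive. Suppose that $U_1,\dots,U_b$ are disjoint, have disjoint rows, and carry $\rho$-tied linkages. If every path of $\cP$ meets each $U_i$ in exactly one path of its linkage, then $\cP$ is $b\rho$-tied.

The next statement combines tied linkages in parallel.

\begin{as}\label{as:parallel}
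Consider $s$ disjoint gates. Suppose that the $i$th has a $\rho$-tied linkage $\cP_i$ from $\In_i$ to $\Out_i$ of large size~$w$, where $\rho\le1$. Let $Z\subseteq G_0$ be disjoint from the regions and joined to each side $B_i$ by $w$ edges. Suppose that all the ends in $Z$ are linked, and that the ends in $B_i$ together with $\Out_i$ are linked in~$B_i$. Then some $\gtrsim sw$ paths of $\bigcup\cP_i$ form a $\rho'$-tied linkage, with $\rho'\gtrsim\rho$, in the union of the gates, $Z$ and these edges.
\end{as}

\begin{proof}
In each~$B_i$, route $q$ paths from the edges to $Z$ to the ends of~$\cP_i$, where $w\lesssim q\le w/2$. Apply~\eqref{as:facts}(e), and keep exactly $q$ of the paths that are not omitted. Each omitted path is now joined to $Z$ avoiding the kept paths.

Consider a colouring with $c$ bichromatic edges. By symmetry, $\lesssim c$ terminals of $Z$ are red. Hence the numbers $d_i$ of omitted paths of $\cP_i$ that are not entirely blue satisfy $\sum d_i\lesssim c$. If $r_i$ kept paths of $\cP_i$ are entirely red, then $H(\cP_i)$ has at least $\rho\min\{r_i,q-d_i\}\ge\rho(r_i-d_i)$ bichromatic edges. Summing gives $\rho\sum r_i\lesssim c$.
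\end{proof}

To combine linkages in series we use the following.

\begin{as}\label{as:series}
Suppose that a linkage traverses a chain $Y_1,\dots,Y_b$ in order. Let it be divided into a bundle $D'_0$ and $b$ pairs of bundles, each bundle having at least $\lambda^\kappa b^2w$ paths. The pairs can be labelled $(D_1,D'_1),\dots,(D_b,D'_b)$ so that the union of the linkage and the chain contains the following disjoint linkages of size~$w$: for each $i\le b$, one from first vertices of $D'_{i-1}$ to first vertices of~$D_i$, and one consisting of paths of~$D'_b$.
\end{as}

\begin{proof}
Initially all paths are \emph{alive}. Before step~$i$, the live paths belong to $D'_{i-1}$ or to unlabelled pairs. Each of these bundles has lost at most $2bw(i-1)$ paths, and the linkages built so far avoid the live paths and $Y_i,\dots,Y_b$.

In~$Y_i$, route $2bw$ paths from the entry vertices of the live paths of $D'_{i-1}$ to those of the other live paths. Apply~\eqref{as:facts}(e) to the segments in $Y_i$ of the latter; the omitted paths die. Some $w$ of the new paths end in the same bundle. Call it~$D_i$, and prolong these $w$ paths at both ends back to first vertices. All paths of $D'_{i-1}$ and $D_i$ now die, and the invariant holds again. At the end, $D'_b$ still has $w$ live paths.
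\end{proof}

We come to the main step. Put
\[
\eps=L^{-1/4},\qquad h=\exp(L^{0.3}),\qquad t_0=\exp(L^{0.6}),\qquad\Lambda=\exp(L^{0.7}).
\]

\begin{as}\label{as:main}
Every $(n,m)$-gate with $m\ge\Lambda^2n^{1+\eps}$ has a linkage from $\In$ to $\Out$ of size at least $m/(\Lambda n^\eps)$ that is $n^{1-\eps}/(\Lambda m)$-tied.
\end{as}

\begin{proof}
We use induction on~$n$. If $n\le\Lambda$, route $\gtrsim m$ paths through the cells of one row. They are $1/m$-tied because the row is connected. So let $n>\Lambda$, and put $x=nm$.

\medskip\noindent\emph{Lanes.}
Take a chain $B_1,B_2,B_3$ in $B$ from the neighbours of the cells to~$\Out$, and route $\gtrsim x$ paths across~$B_1$. Each starts next to a cell and ends at an edge to~$B_2$. Apply~\eqref{as:lanes} to them with the above~$h$ (and $\lambda=h$). By dyadic pigeonholing, we can keep $t$ lanes and $r$ paths in each so that $tr\ge x/L^{O(1)}$, and hence $t\ge h/L^{O(1)}$.

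If $t<t_0$, we say that there are \emph{few lanes}, and we continue with $\lambda=L$. Otherwise there are \emph{many lanes}, and we continue with $\lambda=h$. In the latter case we apply~\eqref{as:lanes}(b) to a maximal admissible family of our lanes. After reducing $t$ and $r$ by factors $\lesssim1$, each lane is joined by $r$ edges to the subgraph~$Z$. In both cases $tr\gtrsim x$, and
\begin{equation}\label{eq:gain}
t^\eps\text{ exceeds every fixed power of }\lambda.\tag{$**$}
\end{equation}
This remains true if $t$ is reduced by another factor $\lesssim1$.

The cells of the kept paths are \emph{active}, and belong to the lanes of these paths. There are $\gtrsim n$ rows with $\gtrsim m$ active cells each. We consider only these rows.

\medskip\noindent\emph{Rows that meet several lanes.}
Suppose that at least half of the rows have active cells in two lanes. Declare each lane \emph{main} or \emph{spare} at random. With probability at least $1/4$, such a row has at least half of its active cells in main lanes and one in a spare lane. Fix $\gtrsim n$ such rows, and one spare cell in each. If there are many lanes, the neighbours of these cells are linked in the graph $W$ formed by $Z$, the spare lanes and the edges between them. If there are few lanes, keep a fraction $1/t_0$ of the rows, whose spare cells belong to the same lane~$W$.

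Select $\lceil m/n\rceil$ main cells from each remaining row. Route from $\In$ through these cells, their paths, $B_2$ and $B_3$ to~$\Out$. This gives $\gtrsim m/t_0$ paths, all avoiding~$W$. In a colouring with $c$ bichromatic edges, we may assume that $\lesssim c$ terminals of $W$ are red. Then $\lesssim c$ of the rows contain a red vertex, so $\lesssim cm/n$ paths are entirely red. The linkage is therefore $\rho$-tied with $\rho\gtrsim n/m$, which is more than we need.

We may now assume that at least half of the rows have all their active cells in one lane, which \emph{owns} them. Pigeonholing again, we reduce to $t$ lanes that own exactly $n'$ rows each, all with the same number $\gtrsim m$ of active cells. Only these cells remain active, and $r$ is now their number per lane. The value of $t$ has dropped by a factor $\lesssim1$, and
\[
n\lesssim tn'\le n,\qquad r\gtrsim n'm .
\]

\medskip\noindent\emph{The inductive step.}
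We shall find integers $b$ and $s\le t$ with $bs\gtrsim t$, and $bs$ disjoint $(n',m')$-gates with $m/s\lesssim m'\le m/s$. We have $m'\gtrsim m/t\ge t^\eps\Lambda^2(n')^{1+\eps}$, so by~\eqref{eq:gain} the induction hypothesis applies to them. It gives $\rho'$-tied linkages of size~$w'$, where
\[
w'=\Bigl\lceil\frac{m'}{\Lambda(n')^\eps}\Bigr\rceil\ge\Lambda,\qquad\rho'=\frac{(n')^{1-\eps}}{\Lambda m'} .
\]
We shall combine them into a linkage from $\In$ to $\Out$ of size $\gtrsim sw'$ that is $\rho$-tied with $\rho\gtrsim b\rho'$. This suffices, by~\eqref{eq:gain}, because
\[
sw'\gtrsim t^\eps\,\frac{m}{\Lambda n^\eps}\qquad\text{and}\qquad b\rho'\gtrsim t^\eps\,\frac{n^{1-\eps}}{\Lambda m}.
\]
Since gates are $\frac12$-linked by definition, the hidden exponents do not grow during the induction.

The smaller gates arise as follows. Let $\cA,\cA'$ be disjoint families of $\gtrsim t$ lanes. In~$A$, route a single linkage to the neighbours of the active cells of~$\cA$, with $\gtrsim tr$ paths from $\In$ and $\gtrsim tr$ paths from the neighbours of the active cells of~$\cA'$. Prolonged through the cells, these become \emph{entry paths} from $\In$ to lanes of~$\cA$, and \emph{bridges} between lanes of $\cA$ and~$\cA'$. Each lane meets at most $r$ of them. Suppose that $C\in\cA$ and $C'\in\cA'$ are joined by $\mu\gtrsim r/s$ bridges. Take $C'$ as the side~$B$, the $\mu$ cells next to it as cells, the rows that it owns as rows, and $C$ with the rest of these bridges as the side~$A$. For $\In$ and $\Out$ we may use any $\gtrsim\mu$ terminals of $C$ and~$C'$. By~\eqref{as:trim}, we obtain an $(n',m')$-gate of the required kind. Disjoint pairs of lanes give disjoint gates.

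\medskip\noindent\emph{Many lanes.}
Here $b=1$. Route $\gtrsim tr$ paths across~$B_2$, starting at the edges from our lanes, and apply~\eqref{as:fork} with arbitrary classes. Let $Z_1$ be the resulting subgraph, and let $Z_2$ be $B_3$ together with the avoided paths. Choose disjoint families $\cA$ and $\cA'$ of $\gtrsim t$ lanes that have $\gtrsim r$ edges to $Z_1$ and to~$Z_2$, respectively. Construct the entry paths and bridges.

There are $\gtrsim t$ lanes that meet $\gtrsim r$ entry paths each. For a suitable $\mu\gtrsim r/t$, the pairs of lanes with fewer than $\mu$ bridges account for at most half of the bridges. A maximal matching among the other pairs has size $\gtrsim t$. Keep $s\gtrsim t$ of its pairs, using at most half of the lanes with many entry paths. Form their gates, with $\In$ at edges to $Z_1$ and $\Out$ at edges to~$Z_2$. By~\eqref{as:parallel}, applied with~$Z$, we get $\gtrsim sw'$ paths that are $\rho$-tied with $\rho\gtrsim\rho'$. Add to $Z_1$ the unused lanes with many entry paths, together with those paths. Now route from $\In$ through~$Z_1$, the tied linkage and $Z_2$ to~$\Out$.

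\medskip\noindent\emph{Few lanes.}
Divide the lanes into two nearly equal families, and construct the entry paths and bridges. Set aside a lane $C_0$ with $\gtrsim r$ entry paths. By dyadic pigeonholing, there are an integer $\mu$ and a simple graph $\Gamma$ on the other lanes, with maximum degree at most $a=r/\mu$ and with $\gtrsim ta$ edges, in which adjacent lanes are joined by at least $\mu$ bridges. In particular $a\lesssim t$, so $\mu\gtrsim m\Lambda/t_0^2$.

We build $b$ disjoint \emph{blocks}. Each has a $\rho$-tied linkage of size~$w$, where $\rho\gtrsim\rho'$ and $sw'\lesssim w\le m$, and two \emph{adapters}, one at each end of the linkage. The adapters are disjoint from each other and from the subgraph in which the linkage is tied. Each is joined by edges to the $w$ ends on its side and by $\gtrsim\mu$ edges to~$B_2$, and the ends of all these edges are linked in it.

Suppose first that $a\le L^\kappa$. Take $s=1$ and a matching of size $b\gtrsim t$ in~$\Gamma$. For each of its edges~$CC'$, use~\eqref{as:chain} to split $C$ into a chain of two members from the bridges to the edges to~$B_2$. Then do the same in $C'$ with the surviving bridges. The first members give the gate, and the second members are the adapters.

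Suppose now that $a>L^\kappa$. By Mader's theorem~\cite{Mad72}, average degree at least $4d$ forces a $d$-connected subgraph. So we can greedily choose disjoint $d$-connected subgraphs of~$\Gamma$, with $d\gtrsim a$, that cover $\gtrsim t$ vertices. Keep $b$ of them whose orders lie between $s_0$ and~$2s_0$, where $bs_0\gtrsim t$. Censor-Hillel, Ghaffari and Kuhn~\cite[Theorem~1.2]{CGK14} proved that a $d$-connected graph on $p$ vertices can be partitioned into $\Omega(d/\log^5p)$ connected dominating sets. In each of our subgraphs, set aside the three smallest sets of such a partition. The rest has at least $s_0/2$ vertices and minimum degree $\gtrsim a$, so it has a matching of size $s\gtrsim s_0\gtrsim a$. Thus $bs\gtrsim t$ and $\mu\gtrsim r/s$.

Let $Z_1,Z_2,Z_3$ be the unions of the lanes and bridges in the three dominating sets. For each edge $CC'$ of the matching, add to $Z_1$ the bridges from one of its lanes to~$C$, and add to $Z_2$ and $Z_3$ the bridges from one of their lanes to~$C'$, in each case without the ends in $C$ or~$C'$. Any $O(\mu)$ terminals of $Z_j$ are linked in it. Indeed, a cut with $c$ edges either separates the majorities of the terminals of two adjacent lanes, in which case $c\gtrsim\mu$, or has all these majorities on one side, in which case the other side has $\lesssim c$ terminals. Form the $s$ gates with $\In$ towards $Z_1$ and $\Out$ towards~$Z_2$. As $sw'\le m\le\mu$, we may apply~\eqref{as:parallel} with~$Z_3$. This gives a block with adapters $Z_1$ and~$Z_2$.

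It remains to put the blocks in series. By~\eqref{as:chain}, $B_3$ contains a chain with $b\le t_0$ members from the edges to $B_2$ to~$\Out$, of width at least $m\Lambda/L^{O(\log t_0)}$. Both this width and $\mu$ exceed $mt_0^4$. So we can route a linkage through $B_2$ and the chain to $\Out$ that has $L^\kappa b^2w$ paths from $C_0$ and from each adapter. By~\eqref{as:series}, we obtain disjoint linkages of size $w$ that join $C_0$ to a first block, each block to the next, and the last block to~$\Out$. Route from $\In$ along the entry paths of $C_0$ and through this whole sequence. We get $\gtrsim w$ paths, and they are $b\rho$-tied by additivity.
\end{proof}

\subsection*{Laps and rungs}

We need many gates in series. Put
\[
N=2^{\lceil4L^{3/4}\rceil},\qquad x_1=K\exp(-L^{0.76}),\qquad n=\bigl\lfloor(x_1/\Lambda^3)^{1/(2+\eps)}\bigr\rfloor,\qquad m=\lceil\Lambda^2n^{1+\eps}\rceil,
\]
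and return to $\lambda=L$. Note that $\sqrt K\exp(-L^{0.76})\le n\le\sqrt K$.

\begin{as}\label{as:copies}
In the cyclic sequence of~\eqref{as:cells}, the part formed by $A$, $B$ and the cells contains a sequence of $N$ disjoint $(n,m)$-gates that can replace it. Between consecutive gates there is a subgraph with linked terminals, matched to $\Out$ of the first and to $\In$ of the second. The regions and these subgraphs are pairwise disjoint, and the rows of each gate meet their union only in the region of that gate.
\end{as}

\begin{proof}
Cut $\Theta$ into at most $n$ rows with $\lesssim K/n$ cells each. By~\eqref{as:facts}(c), we get a gate of size $\gtrsim K$ whose rows avoid $A\cup B$. We show that any such gate, of size $x\ge x_1$, can be replaced by two such gates of size $\gtrsim x$. After $\log_2N$ rounds the sizes are still at least $K/L^{O(\log N)}\ge x_1$, and~\eqref{as:trim} finishes the proof. Throughout, each row has far fewer than $x/L^\kappa$ cells.

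Take a chain $A_1,A_2$ in $A$ from $\In$ to the cells, and a chain $B_1,B_2$ in $B$ from the surviving cells to~$\Out$. Route $\gtrsim x$ paths across~$B_1$. Select two equal classes of $\gtrsim x$ of them whose cells lie in different rows, and apply~\eqref{as:fork}. Let $Z$ be the resulting subgraph, let $S$ be the set of cells of the paths it contains, and let $S'$ be that of the avoided paths. In~$A_2$, route a single linkage to $S$ with $\gtrsim x$ paths from $A_1$ and $\gtrsim x$ paths from~$S'$. Let $S_1,S_2\subseteq S$ be their respective targets. By assigning each row at random to one of these two sets, we shrink them by constant factors so that no row meets both.

Take a chain $Z_1,Z_2,Z_3$ in $Z$ from $S_1$ to~$S_2$. The first gate has its cells in~$S_1$. Its sides are $A_1$ with the paths to~$S_1$, and~$Z_1$. Next comes~$Z_2$. The second gate has its cells in~$S'$. One of its sides is $Z_3$ with $S_2$ and the paths from $S_2$ to~$S'$, and the other is $B_2$ with the avoided paths. Each gate keeps the rows that meet its cells, so the rows that meet $S_2$ are discarded. Finally, restore $\frac12$-linkedness by~\eqref{as:facts}(c).
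\end{proof}

We can now finish the proof. By~\eqref{as:main}, each gate has a $\rho$-tied linkage of size~$n$, where $\rho=n^{1-\eps}/(\Lambda m)\ge\exp(-2L^{3/4})$. Route disjoint cycles around the cyclic sequence, crossing each gate along its linkage, so that they use $w\gtrsim n$ edges of the twist. Deleting these edges leaves $w$ paths, the \emph{laps}. Let $\cP_j$ consist of their segments in the $j$th gate. The graphs $H(\cP_j)$ are pairwise disjoint and meet the laps only in~$\cP_j$.

The first vertices of $\cP_j$ are $(\rho/2)$-linked in $H(\cP_j)$, since a cut with $c$ edges splits at most $c$ paths. So for any two disjoint sets of $y$ laps, $H(\cP_j)$ contains $\gtrsim\rho y$ disjoint paths between the corresponding first vertices, and at least one. Using $L^{O(1)}/\rho$ gates in turn, we obtain a perfect matching across any given bisection. Apply the cut-matching theorem to the laps a suitable constant number of times, ignoring one lap if $w$ is odd. There are enough gates for this. We obtain a linkage $\cQ$ with two properties: each lap contains $O(L^2)$ ends of its paths, and for every partition of the laps into two sets of size at least~$w/3$, at least $200w$ paths of $\cQ$ join the two sets.

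Each $Q\in\cQ$ consists of segments of laps and of \emph{rungs}, which join two cells on laps and otherwise avoid the laps. Independently for each~$Q$, select at random either its odd-numbered or its even-numbered rungs, and direct them along a random direction of~$Q$. The selected rungs are disjoint.

Now restore the contracted cells. A selected rung reaches the cycle of a cell in the interior of one of the two arcs between its poles. Let the lap use the other arc. Prolong the rung along the first arc, to the positive pole at its tail and to the negative pole at its head. Through all other cells, use any arcs. The cycles and the selected rungs form a subgraph $J$ of~$G$, in which every rung has odd length at least three.

Mark the ends of the laps and the poles on them. A \emph{pattern} is a red--blue colouring of the marked vertices, and a \emph{change} is a pair of consecutive marked vertices of a lap with different colours. Put $f=w/L^3$. Call a pattern \emph{balanced} if it has at most $f$ changes, at least $w/3$ entirely red laps, and at least $w/3$ entirely blue laps. There are at most $2^w(4K+1)^f\le4^w$ balanced patterns.

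Fix one. At least $200w-O(fL^2)$ paths of $\cQ$ join a red lap to a blue lap. As these paths are disjoint, at most $f$ of them have a change at one of their cells or between two cells of one of their lap segments. Each of the others, of which there are at least~$100w$, has a rung between a cell with red poles and a cell with blue poles. With probability $1/4$, this rung is selected and directed from red to blue. By Hoeffding's inequality, the probability that this happens fewer than $w$ times is at most~$e^{-10w}$. We may therefore fix the random choices so that every balanced pattern has at least $w$ selected rungs with a red tail and a blue head.

Let $I$ be an independent set of~$J$. Let $d$ be the number of edges of the cycles with no end in~$I$, and let $e$ be the number of rungs with both ends in~$I$. The cycles contribute exactly $d$ to $|V(J)|-2|I|$. The interior of a rung is a path with an even number of vertices, so it contributes at least~$0$, and at least $2$ if both ends of the rung lie in~$I$. Hence
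\[
|V(J)|-2|I|\ge d+2e .
\]
We show that $d+2e\ge f$. Suppose that $d\le f$. Colour a vertex red if it is positive and in~$I$, or negative and not in~$I$. Colour it blue otherwise. An edge of a lap with an end in $I$ is monochromatic, and an edge of the twist with an end in $I$ is bichromatic. So there are at most $f$ changes, and all but at most $3f$ laps are monochromatic and followed by a lap entirely of the other colour. The pattern is therefore balanced. A rung with a red tail and a blue head has both ends in~$I$, so $e\ge w$.

It follows that $\df(G)\ge f\gtrsim\sqrt K\exp(-L^{0.76})$. Hence $K/\df(G)^2\le\exp(L^{0.78})$, which completes the proof of Theorem~\ref{th:main}.\qed

\section{Conclusion}

Deficiency $k$ allows a chromatic number linear in~$k$, by Folkman's theorem, and a distance from bipartiteness that is essentially quadratic in~$k$.

Our proof gives slightly more than Theorem~\ref{th:main}. The subgraph $J$ has maximum degree three. Apart from its construction, we used only that deficiency is superadditive and is positive for odd cycles. Both facts remain true if the maximum defining the deficiency is restricted to subgraphs of maximum degree at most three. So the upper bound holds even if only these subgraphs are required to have large independent sets.

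We have not determined the order of magnitude of~$g$. The factor $\exp((\log k)^{4/5})$ comes from the induction in~\eqref{as:main} and the repeated splitting in~\eqref{as:copies}, and we have not tried to optimise it. Removing it entirely would need a different approach, since logarithmic factors are already lost in~\eqref{as:degree}.

\begin{question}
Is $g(k)=O(k^2)$?
\end{question}

\end{document}
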